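\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oS}{\overline{\mathcal{S}}}
\newcommand{\oB}{\overline{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Krylov--Safonov estimates]{Krylov--Safonov estimates for degenerate or singular fully nonlinear parabolic equations}
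\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the H\"older estimate and the Harnack inequality of Krylov and Safonov for
\[
 u_t-\sigma(|Du|)F(D^2u,Du,x,t)=f,
\]
with no regularity assumption on the coefficients. The diffusivity satisfies only
$-1<\gamma_0\le s\sigma'(s)/\sigma(s)\le\gamma_1$, so it may be singular, degenerate, or alternate between the two. The operator $F$ is $(\lambda,\Lambda)$-elliptic where the spatial gradient is large, and its lower ellipticity constant may vanish elsewhere. The H\"older estimate holds for every $\gamma_0>-1$. The intrinsic Harnack inequality holds when
\[
 \gamma_0>-\frac{2\lambda}{(n-1)\Lambda},
\]
and this threshold is sharp. In particular, we obtain the nondivergence counterpart of the theory of Chen--DiBenedetto and DiBenedetto--Gianazza--Vespri for singular equations, and a parabolic version of the large-gradient estimates of Imbert and Silvestre.
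\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the H\"older estimate and the Harnack inequality for
\begin{equation}\label{eq:main}
 u_t-\sigma(|Du|)F(D^2u,Du,x,t)=f,
\end{equation}
where $f$ is bounded and no modulus of continuity of $F$ is available. The model diffusivity is $\sigma(s)=s^\gamma$ with $\gamma>-1$. We impose two structural conditions.

\smallskip
\noindent{\bf (S1).} The function $\sigma\in C^1((0,\infty))$ is positive, $\sigma(1)=1$, and for some $-1<\gamma_0\le0\le\gamma_1$,
\[
 \gamma_0\le\frac{s\sigma'(s)}{\sigma(s)}\le\gamma_1\qquad\text{for all }s>0.
\]

\noindent{\bf (F1).} There are $0<\lambda\le\Lambda$ and $\nu\ge0$ such that, for all $\mathrm X\in\mathrm{Sym}(n)$ and $\xi\ne0$,
\[
 \PP^-_{\lambda(\xi),\Lambda}(\mathrm X)\le F(\mathrm X,\xi,x,t)\le\PP^+_{\lambda(\xi),\Lambda}(\mathrm X),
 \qquad
 \lambda(\xi):=\begin{cases}\lambda,&|\xi|>\nu,\\0,&|\xi|\le\nu.\end{cases}
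\]
Here $\PP^-_{\lambda,\Lambda}(\mathrm X):=\lambda\tr\mathrm X^+-\Lambda\tr\mathrm X^-$ and $\PP^+_{\lambda,\Lambda}(\mathrm X):=-\PP^-_{\lambda,\Lambda}(-\mathrm X)$ are the Pucci operators.

\smallskip
Put $\MM^\pm(\xi,\mathrm X):=\sigma(|\xi|)\PP^\pm_{\lambda(\xi),\Lambda}(\mathrm X)$. If $|f|\le K$, every solution of \eqref{eq:main} satisfies
\begin{equation}\label{eq:class}
 \MM^-(Du,D^2u)-K\le u_t\le\MM^+(Du,D^2u)+K.
\end{equation}
We write $\cS(\sigma,\nu,K)$ for the class of continuous viscosity solutions of \eqref{eq:class}; see Definition~\ref{def:visc}. All our results concern this class. For $\sigma\equiv1$ and $\nu=0$ it is the parabolic Pucci class, for which both estimates are due to Krylov--Safonov~\cite{KS80} and L.~Wang~\cite{W92}.

For the translation-invariant equation $u_t-|Du|^\gamma F(D^2u)=f$, gradient estimates were proved by Lee--Lee--Yun~\cite{LLY24} and Lee--Lian--Yun--Zhang~\cite{LLYZ25} under convexity or concavity of $F$. Recently J.~Wang~\cite{W26} reached every gradient exponent below one when $|\gamma|$ and $\frac\Lambda\lambda-1$ are small. As stressed in \cite{W26}, the estimates for the Pucci class do not apply to this equation, however small $|\gamma|$ is. Compactness is obtained there by doubling the variables, which uses the translation invariance.

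For equations of $p$-Laplace type in divergence form, measurable coefficients are well understood. H\"older continuity is due to DiBenedetto~\cite{D86} for $p>2$ and to Chen--DiBenedetto~\cite{CD88} for $1<p<2$. DiBenedetto--Gianazza--Vespri proved the intrinsic Harnack inequality for $p>2$ in \cite{DGV08}, and in the sharp singular range $\frac{2n}{n+1}<p<2$ in \cite{DGV10}. Hwang--Lieberman~\cite{HL15} proved H\"older continuity under Orlicz growth, treating degenerate and singular laws separately.

Much less is known in nondivergence form. Parviainen--V\'azquez~\cite{PV20}, Kurkinen--Parviainen--Siltakoski~\cite{KPS23} and Kurkinen--Siltakoski~\cite{KuS23} proved Harnack inequalities for the particular equation $u_t=|Du|^\gamma\Delta_p^Nu$. The work closest to ours is that of Arya--Julin~\cite{AJ25}. They established the weak Harnack inequality, the Harnack inequality and H\"older continuity in $\cS(s^\gamma,0,0)$ for $\gamma>0$. Of their results, only the basic measure estimate covers the singular range $-1<\gamma<0$.

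A second line of work concerns equations that lose ellipticity at small gradients. Imbert--Silvestre~\cite{IS16} proved both estimates for elliptic equations that hold only where $|Du|$ is large; see also Mooney~\cite{M15}. They noted that they had not found a satisfactory parabolic version. S.~Kim~\cite{K14} studied equations that are uniformly parabolic wherever either $|Du|$ or $|u_t|$ is large, a condition that \eqref{eq:class} does not imply. For a condition on $|Du|$ alone, Kim--Lee~\cite{KL25} obtained H\"older estimates when $\frac\Lambda\lambda$ is close to one.

These works leave the following question open:

\smallskip
\emph{``Do the estimates of Krylov and Safonov hold, for arbitrary ellipticity constants, when the diffusion is singular, or when it is elliptic only at large spatial gradients?''}
\smallskip

We answer both parts at once. A constant is called \emph{universal} if it depends only on $n,\lambda,\Lambda,\gamma_0,\gamma_1$. Let $Q_r:=B_r\times(-r^2,0]$.

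\begin{theorem}[H\"older estimate]\label{thm:holder}
Suppose that $\sigma$ satisfies {\bf (S1)}. There is a universal $\alpha\in(0,1)$ such that every bounded $u\in C^0(Q_1)$ that belongs to $\cS(\sigma,\nu,K)$ in the interior of $Q_1$ satisfies
\[
 \|u\|_{C^{\alpha,\frac\alpha2}(Q_{1/2})}\le \mathrm C.
\]
The constant $\mathrm C$ depends only on $n,\lambda,\Lambda,\gamma_0,\gamma_1$ and an upper bound for $\|u\|_{L^\infty(Q_1)}+\nu+K$.
\end{theorem}

Define the intrinsic time at height $h$ and radius $r$, and the critical exponent, by
\[
 \tau(h,r):=\frac{r^2}{\sigma(h/r)},\qquad
 \gamma_*:=-\frac{2\lambda}{(n-1)\Lambda}\qquad(\gamma_*:=-\infty\text{ if }n=1).
\]

\begin{theorem}[Harnack inequality]\label{thm:harnack}
Suppose that $\sigma$ satisfies {\bf (S1)} with $\gamma_0>\gamma_*$. There are universal constants $T\ge1$ and $R\ge2T$ with the following property. Let $h:=u(x_0,t_0)>0$, $r>0$ and $\tau:=\tau(h,r)$. If $u\ge0$ belongs to $\cS(\sigma,\nu,K)$ in a neighborhood of $\oB_{Rr}(x_0)\times[t_0-R\tau,t_0+R\tau]$, then
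\begin{equation}\label{eq:harnack}
 u(x_0,t_0)\le R\Big(\min_{\oB_r(x_0)\times[t_0+T\tau,\,t_0+2T\tau]}u+\nu r+K\tau\Big).
\end{equation}
\end{theorem}

For singular powers no waiting time is needed, and the condition on the exponent is necessary.

\begin{theorem}[The sharp singular range]\label{thm:sharp}
Let $\sigma(s)=s^\gamma$ with $-1<\gamma<0$.
\begin{enumerate}[label=\rm(\alph*)]
\item Let $\gamma>\gamma_*$. There is $\mathrm C=\mathrm C(n,\lambda,\Lambda,\gamma)$ such that, with $h,r,\tau$ as above, if $u\ge0$ belongs to $\cS(\sigma,0,0)$ in a neighborhood of $\oB_{\mathrm Cr}(x_0)\times[t_0-\mathrm C\tau,t_0+\mathrm C\tau]$, then
\[
 \mathrm C^{-1}u(x_0,t_0)\le u\le\mathrm Cu(x_0,t_0)\qquad\text{on }\oB_r(x_0)\times[t_0-\tau,t_0+\tau].
\]
\item Let $\gamma\le\gamma_*$. There is a nonnegative $u\in\cS(\sigma,0,0)$ in $\R^{n+1}$ with $u(0,0)=1$ and $\sup_{\R^n}u(\cdot,t)\to0$ as $t\to\infty$. Hence {\rm(a)} and \eqref{eq:harnack} fail for every choice of the constants.
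\end{enumerate}
\end{theorem}

\begin{remark}
The $p$-Laplacian with $1<p<2$ has $\gamma=p-2$, $\lambda=p-1$ and $\Lambda=1$, and then $\gamma>\gamma_*$ is the classical condition $p>\frac{2n}{n+1}$. Condition {\bf (S1)} also admits, after normalization, the laws $(\kappa^2+s^2)^{\gamma/2}$ uniformly in $\kappa$, sums of powers, and laws for which $\sigma'$ changes sign infinitely often. For $\sigma(s)=s^\gamma$ with $\gamma>0$ and $\nu=K=0$, Theorems~\ref{thm:holder} and~\ref{thm:harnack} are due to Arya and Julin~\cite{AJ25}, who need a smaller reference cylinder. Gradient estimates like those of \cite{LLY24,LLYZ25,W26} are false in the present generality, already for stationary solutions \cite{S87}.
\end{remark}

The choice $\sigma\equiv1$ gives a parabolic version of the estimates in \cite{IS16}.

\begin{corollary}[Ellipticity at large gradients]\label{cor:large}
Let $\sigma\equiv1$. If $u$ is as in Theorem~\ref{thm:holder}, then
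\[
 \|u\|_{C^{\alpha,\frac\alpha2}(Q_{1/2})}\le\mathrm C\big(\|u\|_{L^\infty(Q_1)}+\nu+K\big).
\]
Moreover, \eqref{eq:harnack} holds with $\tau=r^2$. All constants depend only on $n,\lambda,\Lambda$.
\end{corollary}

\begin{proof}
We have $u/A\in\cS(1,\nu/A,K/A)$ for every $A>0$. Take $A>\|u\|_{L^\infty(Q_1)}+\nu+K$ and apply Theorem~\ref{thm:holder}. Theorem~\ref{thm:harnack} applies because $\gamma_0=0>\gamma_*$.
\end{proof}

Unlike \cite{IS16}, we keep the upper ellipticity bound where $|Du|\le\nu$. Some hypothesis is needed there. Otherwise every function of $t$ alone would be a solution, and both conclusions of Corollary~\ref{cor:large} would fail.

\subsection{Outline of the proof}
The main point is a growth lemma: a nonnegative supersolution that is very small at one point is small on most of a cylinder $B_1\times(-\ell,0)$. The length $\ell$ depends on $\sigma$ but not on the solution, so the lemma applies to $u$ and $1-u$ on overlapping cylinders.

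\smallskip
\noindent\emph{Step 1. Covering at a fixed height.}
For fixed $h$, the cylinders of radius $r$ and length $\tau(h,r)$ satisfy Vitali's lemma. From each point of a superlevel set we grow a paraboloid forward in time until it meets $\{u\le h\}$, as Y.~Wang~\cite{W13} does in the uniformly parabolic case.

\smallskip
\noindent\emph{Step 2. Stopping the paraboloids.}
The difficulty is that a paraboloid may not stop before time zero, since positivity can be extinguished. If $\sigma$ is very large at some small slope, positivity spreads almost instantly, and the paraboloids stop when $\ell$ is small. Otherwise positivity survives for a long time, and they stop when $\ell$ is large.

\smallskip
\noindent\emph{Step 3. Induction on the slope.}
The covering needs a density estimate. We obtain it by sliding test functions, following Savin~\cite{S07}; for powers our test functions are those of \cite{AJ25}. The equation gives no Jacobian bound at contacts with small gradient. As in Mooney's elliptic argument~\cite{M15}, we pass to a smaller scale at such contacts. There we apply the growth lemma itself, which at that scale needs the density estimate only at larger slopes. The growth lemma gives density $\frac12$ whatever density is put into it, so the induction loses no constants.

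\smallskip
\noindent\emph{Step 4. Absence of extinction.}
If $\gamma_0>\gamma_*$, a lower bound that has lasted for a time $T$ can be traded for a weaker one that lasts for a time $(1+c)T$. This replaces comparison with a Barenblatt solution. The Harnack inequality then follows from the H\"older estimate by a point selection in the manner of \cite{KS80,D93}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes the notion of solution and its scaling. Section~\ref{sec:barriers} contains the barriers. Section~\ref{sec:growth} derives the growth lemma from a density property, and Section~\ref{sec:density} proves that property. Theorem~\ref{thm:holder} is proved in Section~\ref{sec:holder}, and Theorems~\ref{thm:harnack} and~\ref{thm:sharp} in Section~\ref{sec:harnack}.

\subsection{Notations}
\begin{itemize}
\item Points of $\R^{n+1}$ are written $z=(x,t)$, and $|E|$ is Lebesgue measure.
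\item Unless stated otherwise, $c$ and $\mathrm C$ are positive universal constants, and $A\asymp B$ means $cB\le A\le\mathrm CB$. Dependence on $n,\lambda,\Lambda,\gamma_0,\gamma_1$ is not indicated.
\item A function belongs to a solution class \emph{on} a closed set if it belongs to that class in an open neighborhood of the set.
\item The \emph{slope} of a pair $(h,r)$ is $h/r$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

From now on $\sigma$ satisfies {\bf (S1)}, and we fix a universal $q>\frac{2+\gamma_0}{1+\gamma_0}\ge2$.

\subsection{Viscosity solutions}
At critical points we impose only the weak condition used in \cite{LLY24,W26}. It holds, in particular, for every notion of solution that admits test functions depending on $t$ alone.

\begin{definition}\label{def:visc}
A continuous function $u$ on an open subset of $\R^{n+1}$ belongs to $\oS(\sigma,\nu,K)$ if the following hold at each point $z_0=(x_0,t_0)$.
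\begin{enumerate}[label=(\roman*)]
\item If $\varphi\in C^{2,1}$ touches $u$ from below at $z_0$ and $D\varphi(z_0)\ne0$, then $\varphi_t\ge\MM^-(D\varphi,D^2\varphi)-K$ at $z_0$.
\item If $B\times I$ is a cylinder centered at $z_0$, $\eta\in C^1(I)$, $u(z_0)=\eta(t_0)$, and $\inf_{I}(u(x,\cdot)-\eta)=0$ for every $x\in B$, then $\eta'(t_0)\ge-K$.
\end{enumerate}
We write $u\in\cS(\sigma,\nu,K)$ if both $u$ and $-u$ belong to $\oS(\sigma,\nu,K)$. A \emph{supersolution} is an element of $\oS(\sigma,\nu,0)$.
\end{definition}

If $u\in\oS(\sigma,\nu,K)$, then $u+Kt$ is a supersolution. The next lemma is proved like \cite[Lemma~2.2]{W26}, with $q$ in place of $4$.

\begin{lemma}\label{lem:critical}
If $\eta(t)-A|x-x_0|^q$, with $\eta\in C^1$ and $A\ge0$, touches a supersolution $u$ from below at $(x_0,t_0)$, then $\eta'(t_0)\ge0$.
\end{lemma}

\begin{proof}
Let $(x_0,t_0)=0$. Replacing $A$ by $A+1$ and $\eta$ by $\eta-t^2$ makes the contact strict on a closed cylinder $\oB\times\overline I$. All minimizers $(x_y,t_y)$ of $u-\eta+A|x-y|^q$ on this cylinder then tend to $0$ as $y\to0$. Suppose that along a sequence $y\to0$ some minimizer has $d:=|x_y-y|>0$. Since $\sigma(s)\le s^{\gamma_0}$ for $s\le1$, condition (i) gives
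\[
 \eta'(t_y)\ge-\mathrm C(A)\,d^{\,q(1+\gamma_0)-(2+\gamma_0)}\longrightarrow0,
\]
and we are done. Otherwise $k(y):=\min_{\overline I}(u(y,\cdot)-\eta)$ satisfies $k(y)\le k(x)+A|x-y|^q$ for all small $x,y$. Hence $k\equiv k(0)=0$ near $0$, and (ii) applies.
\end{proof}

\begin{lemma}\label{lem:comparison}
Let $U\subset\R^n$ be bounded and open, and let $u$ be a supersolution on $\overline U\times[t_1,t_2]$. Let $\psi$ be continuous there, with $\psi\le u$ on the parabolic boundary. Suppose that at each $z_0\in U\times(t_1,t_2)$ with $\psi(z_0)>u(z_0)$ one of the following holds:
\begin{enumerate}[label=\rm(\alph*)]
\item $\psi$ is $C^{2,1}$ near $z_0$, and $D\psi\ne0$ and $\psi_t\le\MM^-(D\psi,D^2\psi)$ at $z_0$;
\item $\psi$ is touched from below at $z_0$ by some $\eta(t)-A|x-x_0|^q$ with $\eta'(t_0)\le0$.
\end{enumerate}
Then $\psi\le u$ on $\overline U\times[t_1,t_2]$.
\end{lemma}

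\begin{proof}
Otherwise $u-\psi+\frac\kappa{t_2-t}$ has a negative interior minimum for small $\kappa>0$. This contradicts (i) in case (a), and Lemma~\ref{lem:critical} in case (b).
\end{proof}

We call a supersolution \emph{regular} if it is Lipschitz and semiconcave in $(x,t)$. Every supersolution $u$ on a closed cylinder is a uniform limit of regular ones, namely of the inf-convolutions $\inf_{z'}\{u(z')+|z-z'|^2/\kappa\}$ taken over a compact neighborhood. Indeed, a lower test function for the inf-convolution is, after a translation and the addition of a constant, a lower test function for $u$. So (i) is inherited, and (ii) follows from Lemma~\ref{lem:critical} with $A=0$.

\subsection{Normalization and intrinsic scaling}
By {\bf (S1)}, $\tau(1,1)=1$, and for $k\ge1$,
\begin{equation}\label{eq:tau}
 k\le\frac{\tau(h,kr)}{\tau(h,r)}\le k^{2+\gamma_1},\qquad
 k^{-\gamma_1}\le\frac{\tau(kh,r)}{\tau(h,r)}\le k,\qquad
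 \tau(kh,kr)=k^2\tau(h,r).
\end{equation}
We put $\tau(h,0):=0$. The function $g(s):=s\sigma(s)$ lies between $s^{1+\gamma_0}$ and $s^{1+\gamma_1}$, and
\begin{equation}\label{eq:g}
 (1+\gamma_0)\sigma\le g'\le(1+\gamma_1)\sigma.
\end{equation}
In particular $g$ is an increasing $C^1$ diffeomorphism of $(0,\infty)$.

Let $\sigma_a(s):=\sigma(as)/\sigma(a)$. This law satisfies {\bf (S1)} with the same $\gamma_0,\gamma_1$. If $u\in\oS(\sigma,\nu,K)$ and $b\in\R$, then
\begin{equation}\label{eq:scaling}
 \frac{u(x_0+rx,\,t_0+\tau(h,r)t)-b}{h}\in\oS\Big(\sigma_{h/r},\ \frac{\nu r}h,\ \frac{K\tau(h,r)}h\Big).
\end{equation}
We call this \emph{rescaling by $(h,r)$}. The intrinsic time of $\sigma_{h/r}$ at $(h',r')$ is $\tau(hh',rr')/\tau(h,r)$, so intrinsic cylinders are mapped to intrinsic cylinders. Note that the new law depends only on the slope $h/r$.

\section{Barriers and expansion of positivity}\label{sec:barriers}

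\subsection{Two barriers}
For $A>0$ let
\[
 \omega_A(\varrho):=\int_0^\varrho g^{-1}(As)\,ds,\qquad \mathrm C_0:=1+\frac{n\Lambda}{1+\gamma_0}.
\]
By \eqref{eq:g}, the function $W(x):=\omega_A(|x|)$ satisfies, for $x\ne0$,
\begin{equation}\label{eq:omega}
 \sigma(|DW|)DW=Ax,\qquad 0\le\sigma(|DW|)D^2W\le\frac A{1+\gamma_0}\Id_n.
\end{equation}
The first barrier limits how fast a supersolution can fall. It works for every $\nu$.

\begin{lemma}\label{lem:fall}
Let $u$ be a supersolution on $\oB_1\times[t_1,t_2]$, let $b\in\R$ and $y\in B_1$, and put
\[
 \psi:=b-\omega_A(|x-y|)-\mathrm C_0A(t-t_1).
\]
If $\psi\le u$ on the parabolic boundary, then $\psi\le u$ on the whole cylinder.
\end{lemma}

\begin{proof}
For $\kappa>0$ let $\zeta(s):=se^{-\kappa/s}$ and $\omega^\kappa(\varrho):=\int_0^\varrho g^{-1}(A\zeta(s))\,ds$. Define $\psi^\kappa$ like $\psi$, using $\omega^\kappa$. Since $0<\zeta\le s$ and $0<\zeta'\le1$, the Hessian bounds in \eqref{eq:omega} hold for $\omega^\kappa$. Thus $\psi^\kappa$ satisfies (a) of Lemma~\ref{lem:comparison} where $x\ne y$. It satisfies (b) where $x=y$, because $\omega^\kappa(\varrho)=O(\varrho^q)$. Apply that lemma to $\psi^\kappa-\sup|\psi^\kappa-\psi|$ and let $\kappa\to0$.
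\end{proof}

Fix a universal $m>0$ with $\lambda(m+1)>\Lambda(n-1)$. If $\gamma_0>\gamma_*$, we also require
\begin{equation}\label{eq:chi}
 \chi:=2+\gamma_0(m+1)>0.
\end{equation}
This is possible, since then $2+\gamma_0\max\{1,(n-1)\Lambda/\lambda\}>0$. The second barrier is an advancing front whose gradient stays away from zero.

\begin{lemma}\label{lem:front}
There is a universal $c_0>0$ with the following property. Let $h,T>0$, $0<r\le\varrho_0<\varrho_1$ and $H(\varrho):=h(r/\varrho)^m$. Assume
\[
 \nu\le\frac{mH(\varrho_1)}{\varrho_1},\qquad
 \int_{\varrho_0}^{\varrho_1}\tau(H(\varrho),\varrho)\,\frac{d\varrho}\varrho\le c_0T.
\]
Let $u\ge0$ be a supersolution on $\oB_{\varrho_1}\times[0,T]$, with $u\ge h$ on $\oB_r\times[0,T]$ and on $\oB_{\varrho_0}\times\{0\}$. Then $u(x,T)\ge H(|x|)-H(\varrho_1)$ for $r\le|x|\le\varrho_1$.
\end{lemma}

\begin{proof}
Put $b:=\lambda(m+1)-\Lambda(n-1)$ and $c_0:=b\min\{m^{\gamma_0},m^{\gamma_1}\}$. By hypothesis, for some $a\in(0,c_0]$ the solution of $\varrho'=a\varrho/\tau(H(\varrho),\varrho)$ with $\varrho(0)=\varrho_0$ has $\varrho(T)=\varrho_1$. The function $\psi:=H(|x|)-H(\varrho(t))$ lies below $u$ on the parabolic boundary of $\{r<|x|<\varrho_1\}\times(0,T)$. Where $\psi>0$ we have $|x|<\varrho=\varrho(t)$, so $|D\psi|>mH(\varrho)/\varrho\ge\nu$ and
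\[
 \MM^-(D\psi,D^2\psi)=\frac{b\,g(|D\psi|)}{|x|}\ge\frac b\varrho\,g\Big(\frac{mH(\varrho)}\varrho\Big)\ge\frac{c_0mH(\varrho)}{\tau(H(\varrho),\varrho)}\ge\psi_t.
\]
Lemma~\ref{lem:comparison} gives $\psi\le u$.
\end{proof}

\subsection{Expansion of positivity}

\begin{lemma}\label{lem:step}
There are universal $c_1,c_2\in(0,\frac12)$ with the following property. Let $u\ge0$ be a supersolution on $\oB_{2r}\times[0,T]$ with $u(\cdot,0)\ge h>0$ on $\oB_r$, and let $\tau:=\tau(h,r)$.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $u\ge\frac h2$ on $\oB_{r/2}\times[0,\min\{T,c_1\tau\}]$.
\item If $T\ge c_1\tau$ and $\nu\le c_2h/r$, then $u(\cdot,c_1\tau)\ge c_2h$ on $\oB_{(1+c_2)r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $h=r=1$. For $A:=4g(4)\le4^{2+\gamma_1}$ we have $\omega_A(\frac12)\ge\frac14g^{-1}(\frac A4)=1$. Lemma~\ref{lem:fall} with $b=1$ therefore gives $u(y,t)\ge1-\mathrm C_0At$ for $y\in\oB_{1/2}$. This proves (a).

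For (b), apply Lemma~\ref{lem:front} on $[0,c_1]$ with $h=r=\frac12$, $\varrho_0=1$ and $\varrho_1=1+2c$. The integrand is universally bounded on $[1,2]$, so the integral condition holds for a small universal $c\le\frac12$. We obtain $u(\cdot,c_1)\ge H(1+c)-H(1+2c)$ on $\oB_{1+c}$, and it remains to take $c_2$ small.
\end{proof}

\begin{corollary}\label{cor:expand}
For each $k\ge2$ there is $\beta=\beta(k)\in(0,1)$ with the following property. Given $\sigma,h,r$, there is a time $t_*\in(0,\tau(h,r)/\beta]$ such that, if $\nu\le\beta h/r$, every supersolution $u\ge0$ on $\oB_{2kr}\times[0,t_*]$ satisfies
\begin{equation}\label{eq:expand}
 u(\cdot,0)\ge h\ \text{ on }\oB_r\quad\Longrightarrow\quad u(\cdot,t_*)\ge\beta h\ \text{ on }\oB_{kr}.
\end{equation}
Consequently, for such $\nu$, every supersolution $u\ge0$ on $\oB_{2kr}\times[-\tau(h,r)/\beta,0]$ satisfies
\begin{equation}\label{eq:lateral}
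 u\ge h\ \text{ on }\oB_r\times[-\tau(h,r)/\beta,0]\quad\Longrightarrow\quad u(\cdot,0)\ge\beta h\ \text{ on }\oB_{kr}.
\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:step}(b) in turn to the pairs $(c_2^jh,(1+c_2)^jr)$ with $j\ge0$ and $(1+c_2)^j<k$. The total time $t_*$ does not depend on $u$, and $t_*\le\mathrm C(k)\tau(h,r)$ by \eqref{eq:tau}. For \eqref{eq:lateral}, start at time $-t_*$.
\end{proof}

\section{From a density property to a growth lemma}\label{sec:growth}

\begin{definition}
Let $\mu\in(0,1)$ and $s>0$. A function $u$ has property $\mathrm D(\mu,s)$ in a closed cylinder $\cQ$ if the following holds. Whenever $b\in\R$, $h/r\ge s$, and $\cC:=\oB_r(x_0)\times[t_0-\tau(h,r),t_0]\subset\cQ$,
\begin{equation}\label{eq:D}
 u\ge b\ \text{ on }\cC,\quad u(x_0,t_0)\le b+h
 \quad\Longrightarrow\quad|\{u\le b+5h\}\cap\cC|\ge\mu|\cC|.
\end{equation}
\end{definition}

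The property weakens as $s$ increases, and rescaling by $(h,r)$ turns $\mathrm D(\mu,s)$ into $\mathrm D(\mu,sr/h)$. In this section we assume it and deduce the growth lemma.

\subsection{Forward paraboloids}
For $z=(x,t)$, and for a universal $\Theta\ge1$ fixed in the next lemma, put
\[
 P_h(z,r):=\bigcup_{0\le\varrho\le r}\oB_\varrho(x)\times\{t+\Theta\tau(h,\varrho)\}.
\]
The top of this set is at time $t^+:=t+\Theta\tau(h,r)$. Since $\tau(h,\frac r2)\le\frac12\tau(h,r)$,
\begin{equation}\label{eq:inside}
 P_h(z,r)\supset\oB_{r/2}(x)\times\big[t^+-\tfrac12\Theta\tau(h,r),\,t^+\big].
\end{equation}

\begin{lemma}\label{lem:hole}
There are universal $\Theta,M>1$ and $c_3>0$ with the following property. Let $\nu\le h/r$. Let $u\ge0$ be a supersolution on $\oB_{2r}(x)\times[t,t^+]$ with property $\mathrm D(\mu,h/r)$ there. If $\min_{\oB_r(x)}u(\cdot,t^+)\le h$, then
\[
 |\{u\le Mh\}\cap P_h(z,r)|\ge c_3\mu\,r^n\tau(h,r).
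\]
\end{lemma}

\begin{proof}
Let $\beta:=\beta(4)$, $h':=2h/\beta$ and $\tau':=\tau(h',\frac r4)\asymp\tau(h,r)$. Fix $\Theta$ so that $(1+\frac1\beta)\tau'\le\frac12\Theta\tau(h,r)$. By \eqref{eq:lateral} for the pair $(h',\frac r4)$, there is a point
\[
 (x',t')\in\oB_{r/4}(x)\times[t^+-\tau'/\beta,\,t^+]\qquad\text{with }u(x',t')<h'.
\]
By \eqref{eq:inside}, the cylinder $\oB_{r/4}(x')\times[t'-\tau',t']$ lies in $P_h(z,r)$. Apply \eqref{eq:D} to it with $b=0$, and take $M:=10/\beta$.
\end{proof}

\subsection{The conditional growth lemma}

\begin{proposition}\label{prop:conditional}
For each $\mu\in(0,1)$ there is $\eps=\eps(\mu)\in(0,\frac12)$, and for each law $\sigma$ there is $\ell=\ell(\sigma,\mu)\in[\eps,1/\eps]$, with the following property. Let $u\ge0$ be a supersolution on $\oB_9\times[-\ell,0]$ with property $\mathrm D(\mu,\eps)$ there. If $\nu\le\eps$ and $\min_{\oB_1}u(\cdot,0)\le\eps$, then
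\begin{equation}\label{eq:growth}
 \big|\{u>\tfrac14\}\cap(B_1\times(-\ell,0))\big|\le\tfrac18|B_1|\,\ell.
\end{equation}
\end{proposition}

\begin{proof}
For an integer $N$ chosen in Step~1, put
\[
 h_j:=\tfrac14M^{j-N}\quad(0\le j\le N),\qquad
 E:=\{u>\tfrac14\}\cap\big(B_1\times(-\ell,-\tfrac\ell{16})\big).
\]
It suffices to prove $|E|\le\frac1{16}|B_1|\ell$. In Steps~2--4 we choose $\ell$ and $\eps\le h_0$ so that
\begin{equation}\label{eq:stop}
 \begin{gathered}
 \text{for all $z\in E$ and $0\le j<N$ there is $r\le1$ such that}\\
 \text{$P_{h_j}(z,r)$ lies in $\{t\le0\}$ and meets $\{u\le h_j\}$.}
 \end{gathered}
\end{equation}

\smallskip
\noindent\emph{Step 1: covering.}
Assume \eqref{eq:stop} and fix $j$. For $z=(x,t)\in E$ let $r_z$ be the least such radius. It is positive, since $u(z)>h_j$. We have $u>h_j$ on $P_{h_j}(z,r_z)$ except on its top, where $u\le h_j$ at some point. Lemma~\ref{lem:hole} gives
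\[
 |E_j\cap P_{h_j}(z,r_z)|\ge c_3\mu\,r_z^n\tau(h_j,r_z),\qquad
 E_j:=\{h_j<u\le h_{j+1}\}\cap(B_2\times(-\ell,0)).
\]
Up to a null set, this paraboloid is contained in
\[
 \mathcal K_z:=B_{r_z}(x)\times\big(t-\Theta\tau(h_j,r_z),\,t+\Theta\tau(h_j,r_z)\big).
\]
Vitali's selection gives points $z_i\in E$ such that the $\mathcal K_{z_i}$ are disjoint, and each $\mathcal K_z$ meets some $\mathcal K_{z_i}$ with $r_z\le2r_{z_i}$. In that case $|x-x_i|\le3r_{z_i}$ and, by \eqref{eq:tau}, $|t-t_i|\le\mathrm C\tau(h_j,r_{z_i})$. Hence
\[
 |E|\le\mathrm C\sum_ir_{z_i}^n\tau(h_j,r_{z_i})\le\frac{\mathrm C}\mu|E_j|.
\]
The sets $E_j$ are disjoint, so $N|E|\le\mathrm C\mu^{-1}|B_2|\ell$. We fix $N=N(\mu)$ so that this implies $|E|\le\frac1{16}|B_1|\ell$. This choice does not involve $\ell$ or $\eps$.

\smallskip
\noindent\emph{Step 2: the constants.}
By \eqref{eq:tau} there is $a=a(\mu)\in(0,1)$ with $a\le\Theta\tau(h_j,1)\le1/a$ for all $j$. With $\beta:=\beta(4)$, define in order
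\[
 r_*:=\frac{a^2}{32},\quad\beta_*:=\beta\Big(\frac2{r_*}\Big),\quad\tau_*:=\frac{a\beta_*}{32},\quad
 \ell_*:=\frac{32}{a\beta},\quad J:=\Big\lceil\frac{\ell_*}{c_1\tau_*}\Big\rceil,\quad h_*:=c_2^J\beta h_0.
\]
Here $\beta_*$ is the constant of Corollary~\ref{cor:expand} for $k=2/r_*$. Choose
\[
 0<\eps<\min\{a,\ 1/\ell_*,\ \beta_*h_*,\ c_2h_*/2\}.
\]
None of these numbers depends on $\sigma$. The next two steps cover all laws.

\smallskip
\noindent\emph{Step 3: the case where $\tau(h,1)\le\tau_*$ for some $h\in[h_*,h_0]$.}
Take $\ell:=a$. Given $z=(x,t)\in E$ and $j$, define $r$ by $\Theta\tau(h_j,r)=|t|\in(\frac a{16},a)$. Then $r\le1$. Also $\frac a{16}\le\frac ra$ by \eqref{eq:tau}, so $r\ge2r_*$. The top of $P_{h_j}(z,r)$ is at time $0$. If this paraboloid missed $\{u\le h_j\}$, then \eqref{eq:inside} would give
\[
 u\ge h\qquad\text{on }\oB_{r_*}(x)\times[-\tfrac a{32},0].
\]
Since $\tau(h,r_*)/\beta_*\le\tau_*/\beta_*=\frac a{32}$, \eqref{eq:lateral} would yield $u(\cdot,0)\ge\beta_*h>\eps$ on $\oB_2(x)\supset\oB_1$. This contradiction proves \eqref{eq:stop}.

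\smallskip
\noindent\emph{Step 4: the case where $\tau(h,1)>\tau_*$ for all $h\in[h_*,h_0]$.}
Take $\ell:=\ell_*$. For $z=(x,t)\in E$, the top of $P_{h_j}(z,1)$ is at a time $t^+\le-\frac2{a\beta}+\frac1a\le-\frac1{a\beta}$. Suppose that this paraboloid misses $\{u\le h_j\}$. Then $u(\cdot,t^+)\ge h_0$ on $\oB_1(x)$. By \eqref{eq:expand}, $u\ge\beta h_0$ on $\oB_4(x)\supset\oB_2$ at some time in $(-\ell,0]$.

Starting from that time, apply Lemma~\ref{lem:step} repeatedly, with center $0$, radius $2$ and heights $c_2^i\beta h_0$ for $i=0,1,\dots$. For $i\le J$ the height lies in $[h_*,h_0]$, so a full step lasts at least $c_1\tau_*$. Time $0$ is therefore reached within $J$ steps. Part (a) of the lemma, used in the last step, gives $u(\cdot,0)\ge h_*/2>\eps$ on $\oB_1$. This contradiction again proves \eqref{eq:stop}.
\end{proof}

\section{The density estimate}\label{sec:density}

\begin{proposition}\label{prop:density}
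There are universal $\mu,\delta\in(0,1)$ such that every regular supersolution on a closed cylinder has property $\mathrm D(\mu,s)$ there, for all $s>0$ with $\nu\le\delta s$.
\end{proposition}

\begin{proof}
\emph{Step 1: induction on the slope.}
If $h/r\ge s$, then $r\le h/s$ and $\tau(h,r)=hr/g(h/r)\le hr/g(s)$. The function $u$ is Lipschitz and $r$ is bounded. Hence, for all sufficiently large $s$, depending on $u$ and the cylinder, we have $\osc_\cC u\le h$ on every cylinder $\cC$ in \eqref{eq:D}. So $\mathrm D(\mu,s)$ holds for large $s$, and it is enough to prove
\[
 \mathrm D(\mu,2s)\ \text{ and }\ \nu\le\delta s\quad\Longrightarrow\quad\mathrm D(\mu,s).
\]
Take $b,h,r,\cC$ as in \eqref{eq:D} and rescale. We are reduced to the situation
\begin{equation}\label{eq:reduced}
 u\ge0\ \text{ on }\cC=\oB_1\times[-1,0],\qquad u(0,0)\le1,\qquad\nu\le\delta,\qquad\mathrm D(\mu,2)\text{ holds in }\cC.
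\end{equation}
We must show that $\Sigma:=\{u\le5\}\cap\cC$ has measure at least $\mu|\cC|$. The constants $\mu,\delta$, and an auxiliary radius $\rho$, are fixed in Step~5.

\smallskip
\noindent\emph{Step 2: good vertices.}
Put $A:=4g(6)\in[4,\mathrm C]$, $\omega:=\omega_A$ and $T:=\frac1{\mathrm C_0A}\in[c,\frac14]$. The function $\omega$ is convex and $\omega'(\frac14)=6$, so
\[
 b_0:=\omega(\tfrac14)+3\le\min\{\tfrac92,\ \omega(\tfrac34)\}.
\]
For $(y,t)\in\oB_{1/4}\times[-T,0]$ define the continuous function
\begin{equation}\label{eq:w}
 w(y,t):=\min_{x\in\oB_1}\{u(x,t)+\omega(|x-y|)\}.
\end{equation}
Lemma~\ref{lem:fall}, with $b=\min\{w(y,t_1),b_0\}$, gives
\[
 w(y,t_2)\ge\min\{w(y,t_1),b_0\}-\frac{t_2-t_1}T\qquad\text{for }t_1\le t_2.
\]
Since $w(y,0)\le b_0-2$, the choice $t_2=0$ shows that $0\le w\le b_0-1\le\frac72$. Thus every minimizer in \eqref{eq:w} lies in the open ball $B_1$. Moreover, $w(y,t)+t/T$ is nondecreasing in $t$, with total increase at most $4$.

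Let $L:=16/T$, and let $G$ be the compact set of points $(y,t)\in\oB_{1/4}\times[-\frac T2,0]$ such that
\[
 w(y,t')\ge w(y,t)-L(t-t')\qquad\text{for all }t'\in[-T,t].
\]
For each $y$, Riesz's rising sun lemma shows that this condition fails on a set of times of measure at most $4/L=T/4$. Therefore
\begin{equation}\label{eq:G}
 |G|\ge\tfrac T4|B_{1/4}|\ge c.
\end{equation}
For $(y,t)\in G$ we have
\begin{equation}\label{eq:touch}
 u(x',t')\ge w(y,t)-\omega(|x'-y|)-L(t-t')\qquad\text{on }\oB_1\times[-T,t],
\end{equation}
with equality at $(x,t)$ for each minimizer $x$ in \eqref{eq:w}. Write $G=G_1\cup G_2$, where some minimizer satisfies $|x-y|\ge\rho$ on $G_1$, and some minimizer satisfies $|x-y|\le\rho$ on $G_2$. Both sets are compact.

\smallskip
\noindent\emph{Step 3: contacts away from the vertex.}
Assume $\delta<\omega'(\rho)$. Let $Z\subset\Sigma$ be the compact set of points $(x,t)$ such that $x$ is a minimizer for some $(y,t)\in G$ with $|x-y|\ge\rho$. At such a point, $u(\cdot,t)$ is touched from above by a paraboloid, by semiconcavity. It is touched from below by a function that is $C^2$ in $B_{\rho/2}(x)$. The second derivatives of both are bounded uniformly on $Z$. It follows, as in \cite[Section~3]{IS16}, that $Du(\cdot,t)$ exists and is Lipschitz on each time slice of $Z$. We have $|Du|=\omega'(|x-y|)>\nu$ there, and by \eqref{eq:omega},
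\[
 y=Y(x,t):=x+A^{-1}\sigma(|Du|)Du.
\]
Thus $Y(\cdot,t)$ is a Lipschitz map from the slice of $Z$ onto the slice of $G_1$.

By Alexandrov's theorem, $u$ is twice differentiable at almost every point of $Z$. At such a point put $\mathrm X:=\sigma(|Du|)D^2u$. From \eqref{eq:touch}, \eqref{eq:omega} and Definition~\ref{def:visc}(i),
\[
 \mathrm X\ge-\frac A{1+\gamma_0}\Id_n,\qquad\PP^-_{\lambda,\Lambda}(\mathrm X)\le u_t\le L.
\]
Hence $\|\mathrm X\|\le\mathrm C$. By \eqref{eq:g}, the differential of $\xi\mapsto\sigma(|\xi|)\xi$ has norm at most $(1+\gamma_1)\sigma(|\xi|)$. Therefore $\|D_xY\|\le\mathrm C$ almost everywhere on $Z$. The area formula on each slice and Fubini's theorem give
\begin{equation}\label{eq:G1}
 |G_1|\le\mathrm C|Z|\le\mathrm C|\Sigma|,
\end{equation}
with $\mathrm C$ independent of $\rho$ and $\mu$.

\smallskip
\noindent\emph{Step 4: contacts near the vertex.}
Let $\eps=\eps(\mu)$ and $\ell=\ell(\sigma_{1/\rho},\mu)$ be given by Proposition~\ref{prop:conditional}, and assume
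\begin{equation}\label{eq:rho}
 9\rho\le\frac14,\qquad\frac\rho\eps\le\frac T2,\qquad54\rho+\frac{L\rho}\eps\le\eps.
\end{equation}
For $(y,t)\in G_2$, rescale by $(1,\rho)$ and put
\[
 v(x',t'):=u\big(y+\rho x',\,t+\tau(1,\rho)t'\big)-w(y,t)+\eps\qquad\text{on }\oB_9\times[-\ell,0].
\]
Since $\tau(1,\rho)\le\rho$, only values of $u$ in $B_1\times[-T,t]$ are involved. By \eqref{eq:touch}, \eqref{eq:rho} and $\omega(9\rho)\le54\rho$, we have $v\ge0$. By the definition of $G_2$, $\min_{\oB_1}v(\cdot,0)\le\eps$. By \eqref{eq:reduced}, $v$ has gradient threshold $\nu\rho\le\eps$ and property $\mathrm D(\mu,2\rho)$, hence $\mathrm D(\mu,\eps)$.

Proposition~\ref{prop:conditional} now shows that $u\le w(y,t)+\frac14\le5$ on at least half of $(y,t)+V$, where
\[
 V:=B_\rho\times(-\ell\,\tau(1,\rho),0).
\]
The cylinder $V$ is the same for all points of $G_2$. By Fubini's theorem,
\[
 \tfrac12|V||G_2|\le\int_{G_2}|(z+V)\cap\Sigma|\,dz=\int_V|(z+G_2)\cap\Sigma|\,dz\le|V||\Sigma|.
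\]
Thus $|G_2|\le2|\Sigma|$.

\smallskip
\noindent\emph{Step 5: the order of the choices.}
Together with \eqref{eq:G} and \eqref{eq:G1}, this gives $|\Sigma|\ge c|\cC|$ for a universal $c\in(0,1)$ that does not depend on $\mu$, $\rho$ or $\delta$. We first set $\mu:=c$. This determines $\eps$, and we choose $\rho$ to satisfy \eqref{eq:rho} for all admissible values of $T$. Finally we take $\delta:=\rho^{1/(1+\gamma_0)}$, so that $\delta<g^{-1}(4\rho)\le\omega'(\rho)$.
\end{proof}

\begin{corollary}[Growth lemma]\label{cor:growth}
There is a universal $\eps_0\in(0,\frac12)$, and for each law $\sigma$ there is $\ell\in[\eps_0,1/\eps_0]$, with the following property. If $\nu\le\eps_0$, then \eqref{eq:growth} holds for every supersolution $u\ge0$ on $\oB_9\times[-\ell,0]$ with $\min_{\oB_1}u(\cdot,0)\le\eps_0$.
\end{corollary}

\begin{proof}
Take $\mu,\delta$ from Proposition~\ref{prop:density} and $\eps,\ell$ from Proposition~\ref{prop:conditional}, and put $\eps_0:=\delta\eps$. There is a regular supersolution $v$ with $u\le v\le u+\eps-\eps_0$ on the cylinder. It has property $\mathrm D(\mu,\eps)$, since $\nu\le\delta\eps$. Hence \eqref{eq:growth} holds for $v$, and therefore for $u$.
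\end{proof}

\section{Proof of Theorem~\ref{thm:holder}}\label{sec:holder}

\begin{lemma}\label{lem:osc}
Let $u\in\cS(\sigma,\nu,K)$ have oscillation at most $1$ on $\oB_9\times[-2/\eps_0,0]$. If $\nu\le\eps_0$ and $K\le\eps_0^2/4$, then the oscillation of $u$ on $\oB_1\times[-\eps_0/4,0]$ is at most $1-\eps_0/2$.
\end{lemma}

\begin{proof}
We may assume $0\le u\le1$. The functions
\[
 u_1:=u+K(t+2/\eps_0),\qquad u_2:=1-u+K(t+2/\eps_0)
\]
are nonnegative supersolutions. If the conclusion fails, there are $t_1,t_2\in[-\eps_0/4,0]$ with $\min_{\oB_1}u_i(\cdot,t_i)\le\eps_0$. The cylinders $B_1\times(t_i-\ell,t_i)$ have an intersection of measure at least $\frac34|B_1|\ell$. Since $u_1+u_2\ge1$, this intersection is covered by the two sets $\{u_i>\frac14\}$. By Corollary~\ref{cor:growth} its measure is at most $\frac14|B_1|\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
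Fix $(x_0,t_0)\in Q_{1/2}$ with $t_0<0$. Let $h:=1+2\|u\|_{L^\infty(Q_1)}$ and $\varrho:=2^{-\gamma_1}\eps_0^2/9$. For $r\in(0,1)$ put
\[
 h_j:=(1-\tfrac{\eps_0}2)^jh,\quad r_j:=\varrho^jr,\quad\tau_j:=\tau(h_j,r_j),\quad
 \cQ_j:=\oB_{9r_j}(x_0)\times[t_0-2\tau_j/\eps_0,\,t_0].
\]
By \eqref{eq:tau},
\begin{equation}\label{eq:ratios}
 r^{2+\gamma_1}h^{-\gamma_1}\le\tau_0\le rh,\qquad
 \frac{\varrho^{2+\gamma_1}}2\le\frac{\tau_{j+1}}{\tau_j}\le\frac{\eps_0^2}9.
\end{equation}
Choose $r$, depending only on an upper bound for $h+\nu+K$, so that $\cQ_0\subset Q_1$ and
\[
 \frac{\nu r_j}{h_j}\le\eps_0,\qquad\frac{K\tau_j}{h_j}\le\frac{\eps_0^2}4
\]
for $j=0$. These two inequalities then hold for every $j$. By \eqref{eq:ratios}, $\cQ_{j+1}\subset\oB_{r_j}(x_0)\times[t_0-\eps_0\tau_j/4,t_0]$. Rescaling by $(h_j,r_j)$ and using Lemma~\ref{lem:osc}, we find by induction that $\osc_{\cQ_j}u\le h_j$ for all $j$.

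The radii and lengths of the $\cQ_j$ decay at most at a universal geometric rate. Hence, for a universal $\alpha\in(0,1)$ and a constant $\mathrm C$ as in the theorem,
\[
 |u(x,t)-u(x_0,t_0)|\le\mathrm C\big(|x-x_0|+|t-t_0|^{\frac12}\big)^\alpha\qquad\text{for }(x,t)\in Q_1,\ t\le t_0.
\]
The case $t_0=0$ follows by continuity.
\end{proof}

\section{Proofs of Theorems~\ref{thm:harnack} and~\ref{thm:sharp}}\label{sec:harnack}

\subsection{Absence of extinction}
In this subsection and the next we assume $\gamma_0>\gamma_*$. The assumption enters only through \eqref{eq:chi}, in the following lemma. The lemma converts the duration of a lower bound into intrinsic time.

\begin{lemma}\label{lem:convert}
There is a universal $c_4\in(0,1)$ with the following property. Given $\sigma$ and $h,r,T>0$, there are $h'\le h$ and $r'\ge r$ with
\[
 \tau(h',r')\ge c_4T,\qquad\frac h{h'}+\frac{r'}r\le\mathrm C\Big(1+\frac T{\tau(h,r)}\Big)^{\mathrm C},
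\]
such that, if $\nu\le c_4h'/r'$, every supersolution $u\ge0$ on $\oB_{2r'}\times[0,T]$ satisfies
\[
 u\ge h\ \text{ on }\oB_r\times[0,T]\quad\Longrightarrow\quad u(\cdot,T)\ge h'\ \text{ on }\oB_{r'}.
\]
\end{lemma}

\begin{proof}
Let $H(\varrho):=h(r/\varrho)^m$ and $\phi(\varrho):=\tau(H(\varrho),\varrho)$. By {\bf (S1)} and \eqref{eq:chi}, $\varrho\phi'\ge\chi\phi$. If $\phi(2r)\ge c_0\chi T$, take $(h',r'):=(h,r)$ and note that $\phi(2r)\asymp\tau(h,r)$. Otherwise choose $r'>r$ with $\phi(2r')=c_0\chi T$. Then
\[
 \int_r^{2r'}\phi(\varrho)\frac{d\varrho}\varrho\le\frac{\phi(2r')}\chi=c_0T,\qquad
 \Big(\frac{2r'}r\Big)^\chi\le\frac{\phi(2r')}{\phi(r)}=\frac{c_0\chi T}{\tau(h,r)}.
\]
Put $h':=H(r')-H(2r')\asymp H(2r')$, so that $\tau(h',r')\asymp\phi(2r')\asymp T$. Lemma~\ref{lem:front}, with $\varrho_0=r$ and $\varrho_1=2r'$, gives the conclusion.
\end{proof}

\begin{lemma}\label{lem:survive}
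For each $T\ge1$ there is $b=b(T)\in(0,\frac12]$ with the following property. Let $\nu\le bh/r$, and let $u\ge0$ be a supersolution on $\oB_{r/b}\times[0,T\tau(h,r)]$ with $u(\cdot,0)\ge h$ on $\oB_r$. Then $u\ge bh$ on $\oB_{br}\times[0,T\tau(h,r)]$.
\end{lemma}

\begin{proof}
Rescale so that $h=r=1$. By Lemma~\ref{lem:step}(a), the bound
\[
 u\ge b_i\qquad\text{on }\oB_{b_i}\times[0,T_i]
\]
holds with $b_0=\frac12$ and $T_0=c_1$. Suppose that it holds for some $i$ with $T_i<T$. Lemma~\ref{lem:convert} gives $u(\cdot,T_i)\ge h'$ on $\oB_{r'}$, with $\tau(h',r')\ge c_4T_i$. By Lemma~\ref{lem:step}(a), the bound then holds for $i+1$, with
\[
 T_{i+1}:=\min\{T,(1+c_1c_4)T_i\}
\]
and with $b_{i+1}$ depending only on $b_i$ and $T$. We reach $T$ after a number of steps that depends only on $T$. If $b$ is small enough, the conditions on $\nu$ and on the domain hold at each step.
\end{proof}

\begin{lemma}\label{lem:double}
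There is a universal $N_0$, and for each law $\sigma$ there are $\hat h,\hat r,\hat t$ with
\[
 N_0^{-1}\le\hat h\le\tfrac12,\qquad2\le\hat r\le N_0,\qquad\tau(\hat h,\hat r)\ge2,\qquad0<\hat t\le N_0,
\]
such that the following holds. If $\nu\le N_0^{-1}$ and $u\ge0$ is a supersolution on $\oB_{N_0}\times[0,N_0]$ with $u(\cdot,0)\ge1$ on $\oB_1$, then $u(\cdot,\hat t)\ge\hat h$ on $\oB_{\hat r}$.
\end{lemma}

\begin{proof}
Let $T:=2/c_4$ and $b:=b(T)$. By Lemma~\ref{lem:survive}, $u\ge b$ on $\oB_b\times[0,T]$. Apply \eqref{eq:expand} with $k=2/b$, starting from each time in $[0,T]$. The delay $t_*$ is the same for all starting times, so $u\ge\beta(k)b$ on $\oB_2\times[t_*,t_*+T]$. Lemma~\ref{lem:convert} on this cylinder provides $\hat h$ and $\hat r$, with $\hat t:=t_*+T$ and $\tau(\hat h,\hat r)\ge c_4T=2$.
\end{proof}

For a general pair $(h,r)$, let $\hat h,\hat r$ be the numbers belonging to the law $\sigma_{h/r}$. We call $(h\hat h,r\hat r)$ the \emph{successor} of $(h,r)$. Its intrinsic time is at least $2\tau(h,r)$, and a lower bound passes from a pair to its successor within time $N_0\tau(h,r)$. Since $\hat h$ and $\hat r$ depend only on the slope, taking successors commutes with the dilations $(h,r)\mapsto(\kappa h,\kappa r)$.

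\subsection{The Harnack inequality}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Rescale so that $(x_0,t_0)=0$ and $h=r=1$. We may assume $\nu+K\le1/R$, since otherwise there is nothing to prove. The argument uses $u$ only on a universal cylinder and requires only a universal upper bound on $\nu$. Both are ensured by taking $R$ large at the end.

\smallskip
\noindent\emph{Step 1: a chain of scales.}
Start from a pair $(h_0,r_0)$ of very large slope, and let $(h_{j+1},r_{j+1})$ be the successor of $(h_j,r_j)$. Each step multiplies the slope by a factor in $[N_0^{-2},\frac14]$. Let $J$ be the first index with $h_J\le r_J$. After dilating all the pairs by one factor, we have $r_J=1$ and $N_0^{-2}\le h_J\le1$. With $\tau_j:=\tau(h_j,r_j)$,
\begin{equation}\label{eq:sums}
 \sum_{j\le J}r_j\le2,\qquad\sum_{j\le J}\tau_j\le2\tau_J\le\mathrm C_1:=2N_0^{2\gamma_1},\qquad h_0\ge2^JN_0^{-2}.
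\end{equation}
Since $J\to\infty$ with the initial slope, we may assume that $h_0>\max_{\oB_2\times[-\mathrm C_1,0]}u$.

\smallskip
\noindent\emph{Step 2: point selection.}
Put $z_J:=0$, so that $u(z_J)\ge h_J$. Given $z_j=(x_j,t_j)$ with $u(z_j)\ge h_j$, let
\[
 \cC_j:=\oB_{r_j}(x_j)\times[t_j-\tau_j,t_j].
\]
If $u\ge h_{j-1}$ at some point of $\cC_j$, call that point $z_{j-1}$. By \eqref{eq:sums} all these cylinders lie in $\oB_2\times[-\mathrm C_1,0]$, so the process stops at some $j\ge1$. For this $j$,
\[
 u(z_j)\ge h_j,\qquad0\le u\le N_0h_j\quad\text{on }\cC_j.
\]
After rescaling by $(h_j,r_j)$, the gradient threshold is at most $N_0^2$ and the source is at most $\mathrm C_1N_0^2$. Theorem~\ref{thm:holder} therefore gives a universal $\kappa\in(0,\frac12)$ such that
\[
 u(\cdot,t_j)\ge\kappa h_j\qquad\text{on }\oB_{\kappa r_j}(x_j).
\]

\smallskip
\noindent\emph{Step 3: return to the unit scale.}
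For $t\ge-\mathrm C_1$, the function $v:=u+K(t+\mathrm C_1)\ge u$ is a nonnegative supersolution. The pairs $(\kappa h_i,\kappa r_i)$ with $j\le i\le J$ form a chain of successors whose slopes are at least $N_0^{-2}$. Lemma~\ref{lem:double} and \eqref{eq:sums} give $v\ge\kappa N_0^{-2}$ on $\oB_\kappa(x_j)$ at some time in $[-\mathrm C_1,N_0\mathrm C_1]$.

By \eqref{eq:expand} with $k=4/\kappa$, we then have $v\ge c$ on $\oB_4(x_j)\supset\oB_2$ at some time in $[-\mathrm C_1,T]$, where $T\ge1$ is universal. Starting from that time, apply Lemma~\ref{lem:survive} to the unit ball centered at each point of $\oB_1$. Since $\tau(c,1)\asymp1$, this gives a universal $c'>0$ with $v\ge c'$ on $\oB_1\times[T,2T]$. On that cylinder,
\[
 u\ge c'-\frac{2T+\mathrm C_1}R\ge\frac1R
\]
if $R$ is large. This is \eqref{eq:harnack}.
\end{proof}

\subsection{Singular powers}
Put $\theta:=-\gamma\in(0,1)$ and $p:=2+\gamma$, so that $\tau(h,r)=h^\theta r^p$. We take $\gamma_0=\gamma$ and $\gamma_1=0$.

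\begin{proof}[Proof of Theorem~\ref{thm:sharp}(a)]
We use a supersolution that is infinite on the lateral boundary, an idea taken from \cite{KPS23}. Rescale so that $u(0,0)=1$ and $r=1$. Let $T,R$ be as in Theorem~\ref{thm:harnack}. The set
\[
 \Gamma:=\{(x,-T\tau(2R,\varrho)):|x|\le\varrho\le2\}
\]
is connected and contains the origin. If $u=2R$ at one of its points, then \eqref{eq:harnack} at that point, with radius $\varrho$, gives $2R\le Ru(0,0)=R$, which is false. Hence $u<2R$ on $\Gamma$. In particular, $u(\cdot,-T_1)\le2R$ on $\oB_2$, where $T_1:=T\tau(2R,2)\ge1$.

Let $d(x):=2^q-|x|^q$, $k:=p/\theta$ and $W:=d^{-k}$. Since $\theta(k+1)=2$ and $q(1-\theta)>2-\theta$, for $0<|x|<2$ we have
\[
 |DW|^{-\theta}\PP^+_{\lambda,\Lambda}(D^2W)\le\mathrm C|x|^{q-2-\theta(q-1)}d^{\,\theta(k+1)-k-2}\le\mathrm CW.
\]
So for a large universal $A$, the function
\[
 \Psi:=2R+A(t+T_1+1)^{1/\theta}W(x)
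\]
satisfies $\Psi_t\ge\MM^+(D\Psi,D^2\Psi)$ where $x\ne0$. Where $x=0$, the function $-\Psi$ satisfies (b) of Lemma~\ref{lem:comparison}. We apply that lemma to $-u$ and $-\Psi$ on $\oB_\varrho\times[-T_1,1]$, with $\varrho<2$ so close to $2$ that $\Psi\ge u$ on the lateral boundary. This gives $u\le\mathrm C_2$ on $\oB_1\times[-1,1]$ for a universal $\mathrm C_2\ge1$, which is the upper bound.

Suppose that $u(z)=h_1:=\frac1{2\mathrm C_2}$ at some $z\in\oB_1\times[-1,1]$. Choose $r_1\ge1$ with $\tau(h_1,r_1)=1$. The upper bound, centered at $z$ and with radius $r_1$, gives $u(0,0)\le\frac12$, which is false. By continuity, $u>h_1$ on $\oB_1\times[-1,1]$. All the cylinders used in this proof have universal size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(b)]
We use a Barenblatt-type solution in a fictitious dimension, in the sense of \cite{PV20}. The matrix $\mathrm A(x):=\Lambda\Id_n+(\lambda-\Lambda)\frac{x\otimes x}{|x|^2}$ has eigenvalues in $[\lambda,\Lambda]$. For radial functions, with $r=|x|$, the equation $u_t=|Du|^\gamma\tr(\mathrm AD^2u)$ reads
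\begin{equation}\label{eq:radial}
 u_t=\frac\lambda{p-1}\Big(\Phi_r+\frac{d-1}r\Phi\Big),\qquad\Phi:=|u_r|^{p-2}u_r,\qquad d:=1+(p-1)\frac{(n-1)\Lambda}\lambda.
\end{equation}
Put $p':=\frac p{p-1}$, $k:=\frac{p-1}\theta$ and $c:=\frac\lambda{p-1}(\frac p\theta)^{p-1}$, and consider
\[
 u(x,t):=a(t)\big(b(t)+|x|^{p'}\big)^{-k}.
\]
Since $kp'=p/\theta$ and $(k+1)(p-1)=k$, we have $\Phi=-(\frac p\theta)^{p-1}a^{-\theta}ru$. Thus \eqref{eq:radial} becomes
\[
 \frac{a'}a-\frac{kb'}{b+r^{p'}}=-ca^{-\theta}\Big(d-\frac p\theta+\frac{kp'b}{b+r^{p'}}\Big).
\]
This is solved by
\[
 a(t):=(1-cEt)^{1/\theta},\qquad b(t):=\exp\Big(cp'\int_0^ta^{-\theta}\Big),
\]
where
\[
 E:=d\theta-p=(p-1)\Big(\theta\,\frac{(n-1)\Lambda}\lambda-2\Big).
\]
The hypothesis $\gamma\le\gamma_*$ says exactly that $E\ge0$. Hence $u$ is defined for all $t\le0$, and $u(0,0)=1$.

If $E=0$, put $t_e:=\infty$; then $u\le e^{-kcp't}$. If $E>0$, put $t_e:=1/(cE)$ and $u:=0$ for $t\ge t_e$; then $0\le u\le a(t)=o(t_e-t)$ as $t\uparrow t_e$. In both cases $u$ is continuous on $\R^{n+1}$, it is differentiable in $x$ and in $t$, and $\sup u(\cdot,t)\to0$ as $t\to\infty$.

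Where $Du\ne0$, the function $u$ is a classical solution, so $\pm u$ satisfy Definition~\ref{def:visc}(i). A test function $\eta(t)$ can touch $u$ only where $Du=0$, and there $\eta'=u_t$. For $t\ge t_e$ we have $u_t=0$. For $x=0$ and $t<t_e$ we have $u_t\le0$, and contact from below is impossible because $u(\cdot,t)$ has a strict maximum. Thus $\pm u$ also satisfy (ii), and $u\in\cS(\sigma,0,0)$.

Finally, let $r\to\infty$ in (a) or in \eqref{eq:harnack}, with $(x_0,t_0)=0$. Either estimate would bound $u(0,t)$ from below for large $t$, which is impossible.
\end{proof}

\end{document}
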